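\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremI}{Theorem I}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\wto}{\stackrel{*}{\rightharpoonup}}
\newcommand{\Hd}{\mathcal H^{d}\llcorner}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Lane--Emden concentration in higher dimensions]{Sharp concentration and failure of energy quantization for the Lane--Emden problem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of $-\Delta u=u^p$ in dimension $n\ge3$ as $p\to+\infty$, under the energy bound which, in the plane, forces the energy to be a multiple of $8\pi e$. The energy now concentrates on a stationary varifold of codimension two. We prove that its density is at least $8\pi e$, and that it is an integer multiple of $8\pi e$ wherever the limit height of the solutions does not exceed $\sqrt e$. We also prove that this threshold is optimal: in every dimension $n\geq 3$ there are solutions whose limit densities fill an interval.
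\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an open subset of $\R^n$. We are interested in the classical solutions of the Lane--Emden equation
\begin{equation}\label{LE}
-\Delta u=u^p,\qquad u>0\qquad\text{in }\Omega
\end{equation}
when the exponent $p$ is large. To a solution $u_p$ we associate the measures
\[
\mu_p:=p|\nabla u_p|^2dx,\qquad \nu_p:=p\,u_p^{p+1}dx,\qquad m_p:=p\,u_p^p\,dx .
\]
The first two describe the energy, and the third one is the flux of $pu_p$.

For $n=2$ the limit $p\to+\infty$ is well understood. Least energy solutions were analyzed in \cite{RW,AG}. General families were treated in \cite{DIP1,DIP2,DGIP,T}, with the following outcome.

\begin{theoremI}
Let $\Omega\subset\R^2$ be smooth and bounded, and let $u_p$ solve \eqref{LE} with
\begin{equation}\label{dirichlet}
u_p=0\ \text{ on }\partial\Omega,\qquad p\int_\Omega|\nabla u_p|^2dx\le C .
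\end{equation}
Then, along a subsequence, there are distinct points $x_1,\dots,x_k\in\Omega$ such that
\[
\nu_p\wto 8\pi e\sum_{i=1}^k\delta_{x_i},\qquad m_p\wto8\pi\sqrt e\sum_{i=1}^k\delta_{x_i},\qquad \|u_p\|_\infty\to\sqrt e .
\]
\end{theoremI}

De Marchis, Fourti and Ianni \cite{DFI} proved the analogous statement for a nonlinear Neumann problem. Their argument has three parts: an exhaustion of the concentration points, a local Pohozaev identity which fixes the mass of each peak, and Green's representation formula at the peak, which fixes its height. Sign-changing solutions and systems have also been studied, again in the plane (see \cite{DIP1,BT,GP}).

For $n\ge3$ large exponents are supercritical. When $p$ is fixed, Wang and Wei \cite{WW} showed that energy can only concentrate on rectifiable sets of dimension $n-2\frac{p+1}{p-1}$. This number tends to
\[
d:=n-2
\]
as $p\to+\infty$. Moreover the solutions of Theorem I, regarded as functions on $\Omega\times\R^d$, concentrate on $d$-planes with density $8\pi e$. This leads to the following questions, to which we know of no previous answer:
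\begin{itemize}
\item Is $8\pi e$ the least possible energy density in every dimension?
\item Is the density always an integer multiple of $8\pi e$?
\item Is the limit height still $\sqrt e$?
\end{itemize}
We show that the first answer is yes, that the other two are no, and that the second property follows from the third.

We work locally, and we assume that
\begin{equation}\label{H}
\sup_p\ p\int_K\big(u_p+u_p^{p+1}\big)\,dx<+\infty\qquad\text{for every compact }K\subset\Omega .
\end{equation}
In a smooth bounded domain this follows from \eqref{dirichlet}, by testing the equation with $u_p$ and with the torsion function. No $L^\infty$ bound is assumed.

\begin{theorem}\label{main}
Let $n\ge3$ and let $(u_p)$, $p\to+\infty$, be solutions of \eqref{LE} satisfying \eqref{H}. Along a subsequence there exist a relatively closed, countably $d$-rectifiable set $\Sigma\subset\Omega$ and locally bounded functions $\theta,c\geq0$ on $\Sigma$ such that:
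\begin{itemize}
\item[$(i)$] $u_p\to0$ locally uniformly in $\Omega\setminus\Sigma$,
\[
\mu_p\wto\theta\,\Hd\Sigma,\qquad \nu_p\wto\theta\,\Hd\Sigma,\qquad m_p\wto c\,\Hd\Sigma,
\]
and the varifold carried by $\Sigma$ with density $\theta$ is stationary;
\item[$(ii)$] $\theta\ge8\pi e$ at $\mathcal H^d$-a.e.\ point of $\Sigma$;
\item[$(iii)$] at $\mathcal H^d$-a.e.\ point of $\Sigma$,
\[
c^2\le 8\pi\theta\Big\lfloor\frac{\theta}{8\pi e}\Big\rfloor .
\]
\end{itemize}
\end{theorem}

Point $(i)$ follows a well-known scheme. The content of the theorem is in $(ii)$ and $(iii)$, where the planar solutions give equality. Define the limit height
\[
M(x):=\lim_{r\to0}\ \limsup_{p\to+\infty}\ \sup_{B_r(x)}u_p\in[0,+\infty].
\]
Since $\nu_p=u_p\,m_p$, we have $\theta\le Mc$ a.e.\ on $\{M<+\infty\}$. Combining this with $(iii)$ we obtain:

\begin{corollary}\label{cor}
For $\mathcal H^d$-a.e.\ $x\in\Sigma$ there is an integer $k\ge1$ such that
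\[
8\pi e\,k\le\theta(x)\le8\pi M(x)^2\,k .
\]
In particular, if $\limsup_p\|u_p\|_\infty\le\sqrt e$, then $\theta=8\pi e\,k$ and $c=8\pi\sqrt e\,k$ a.e., so the limit is $8\pi e$ times a stationary integral varifold.
\end{corollary}

The constant $\sqrt e$ in the last statement cannot be increased. Write $x=(y,z)\in\R^2\times\R^d$, and let $D$ be the unit disc of $\R^2$ and $P:=\{y=0\}$.

\begin{theorem}\label{counter}
There exists $M_*>\sqrt e$ with the following property. Let $n\ge3$, $M\in(\sqrt e,M_*)$, and let $L_p>0$ satisfy $L_p^{-2/p}\to M$. For $p$ large there is a solution $u_p$ of \eqref{LE} in $\Omega=D\times\R^d$ which vanishes on $\partial\Omega$, depends only on $|y|$ and $z_1$, has minimal period $L_p$ in $z_1$, and satisfies \eqref{H} and
\[
\|u_p\|_\infty\to M,\qquad \nu_p\wto\frac{4\pi M^2}{\log M}\,\Hd P,\qquad m_p\wto\frac{4\pi M}{\log M}\,\Hd P .
\]
\end{theorem}

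The function $4\pi M^2/\log M$ equals $8\pi e$ at $M=\sqrt e$ and increases afterwards. So the densities fill an interval with left endpoint $8\pi e$. Choosing $1/L_p\in\mathbb N$ we get solutions of the Dirichlet problem on the fixed compact manifold $D\times(\R/\mathbb Z)^d$, and the limits of their total energies fill the same interval.

These results may be compared with those known for other concentration problems. Limit interfaces of the Allen--Cahn equation have integer multiplicity \cite{HT}. For the Ginzburg--Landau equation the limit is a stationary rectifiable varifold of codimension two \cite{LR,BBO}, and Pigati and Stern \cite{PS} proved that integrality fails. Their examples consist of several helical filaments, and there is a gap above the least density. Here quantization already fails for a single straight filament, and there is no gap above $8\pi e$.

We do not determine the full set of possible densities. The constant $M_*$ is not explicit, we do not claim that the upper bound in Corollary \ref{cor} is optimal when $M>\sqrt e$, and we do not study concentration on $\partial\Omega$.

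Our proofs follow the three steps of \cite{DFI}, with one essential change. The Pohozaev identity now contains the derivatives along the concentration set. These are negligible in the energy but not in the identity, which therefore becomes an inequality. In Section \ref{sec:exh} we exhaust the sheets which cross a generic two-dimensional slice. The selection of slices is in the spirit of Lin \cite{Lin}. In Section \ref{sec:ref} we prove Theorem \ref{main}. There we use the Pohozaev identity in the form of Pacard's monotonicity formula \cite{P}, over exponentially many scales, and compare it with Green's formula at a point of the sheet. In Section \ref{sec:ex} we show that the inequality can be strict and we prove Theorem \ref{counter}. Some linear estimates are collected in Appendix \ref{app}.

\section{Notations}\label{sec:not}

We set $\alpha:=2/(p-1)$. Balls of $\R^n$ and $\R^d$ are denoted by $B_r(x)$ and $B^d_r(z)$, and $Q_\ell(z):=D\times B^d_\ell(z)$. If $\omega_d$ is the volume of $B_1^d$, then $|\mathbb S^{n-1}|=2\pi\omega_d$. For a measure $\lambda$ we write
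\[
\Theta_\lambda(x,r):=\frac{\lambda(B_r(x))}{\omega_dr^d}.
\]
We also define
\[
Z_p:=\{u_p\ge\tfrac12\},\qquad \bar u_p(x,r):=\fint_{\partial B_r(x)}u_p,\qquad w_p(x,r):=r^\alpha\Big(\fint_{\partial B_r(x)}u_p^2\Big)^{1/2}.
\]
Outside $Z_p$ the densities of $\nu_p$ and $m_p$ are at most $p2^{-p}$. The symbol $o(1)$ refers to $p\to+\infty$, and $C$ denotes constants independent of $p$.

\subsection{Three identities}
Green's formula at the center of a ball reads
\begin{equation}\label{green}
\bar u_p(x,r)=\bar u_p(x,R)+\frac1{2\pi p}\int_r^R\Theta_{m_p}(x,\rho)\,\frac{d\rho}\rho .
\end{equation}
The local Pohozaev identity is
\begin{equation}\label{stress}
\dive\Big[\Big(\mu_p-\frac2{p+1}\nu_p\Big)I-2p\,\nabla u_p\otimes\nabla u_p\Big]=0 .
\end{equation}
Pacard's functional is
\begin{equation}\label{pac}
\begin{split}
\mathcal P_p(x,r)&:=r^{2\alpha}\Big(\Theta_{\mu_p}-\frac2{p+1}\Theta_{\nu_p}\Big)+2\pi p\alpha\,w_p^2\\
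&\;=\frac{p-1}{p+1}\,r^{2\alpha}\Theta_{\nu_p}+2\pi p\,r\,w_p\,\partial_rw_p ,
\end{split}
\end{equation}
where the second line follows by testing the equation with $u_p$. The monotonicity formula of \cite{P} and the Cauchy--Schwarz inequality give
\begin{equation}\label{mono}
r\,\partial_r\mathcal P_p=4\pi p\,r^{2\alpha}\fint_{\partial B_r(x)}(r\partial_ru_p+\alpha u_p)^2\ \ge\ 4\pi p\,(r\partial_rw_p)^2 .
\end{equation}
By homogeneity these formulas also hold for $-\Delta u=\lambda u^p$, with $\lambda>0$, if $\nu_p$ and $m_p$ are multiplied by $\lambda$.

\section{Exhaustion of concentration sheets}\label{sec:exh}

In this section and in the next one $(u_p)$ is as in Theorem \ref{main}, and $K\subset\Omega$ is a fixed compact set.

\subsection{Uniform estimates}

\begin{lemma}\label{est}
There exist $r_0,h_0,c_0,C>0$ such that, for $p$ large, $\dist(x,K)\le r_0$ and $e^{-ph_0}\le r\le r_0$:
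\begin{itemize}
\item[$(i)$] $\Theta_{\mu_p}(x,r)+\Theta_{\nu_p}(x,r)+\Theta_{m_p}(x,r)\le C$;
\item[$(ii)$] $w_p(x,r)^2+\bar u_p(x,r)\le C(1+|\log r|)/p$;
\item[$(iii)$] if $x\in Z_p$, then $\Theta_{\mu_p}(x,r)\ge c_0$;
\item[$(iv)$] if $B_r(x)\cap Z_p=\emptyset$, then $p|\nabla u_p(x)|\le C/r$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $r_0<\frac1{100}\min\{1,\dist(K,\partial\Omega)\}$. We prove $(i)$ and $(ii)$ for $\dist(x,K)\le2r_0$.

Since $u^2+u^p\le 2(u+u^{p+1})$ for $p\geq2$, assumption \eqref{H} and Caccioppoli's inequality give local bounds for $m_p$ and $\mu_p$. They also give $R\in(4r_0,8r_0)$ with $p\fint_{\partial B_R(x)}(u_p+u_p^2)\le C$, so that $\mathcal P_p(x,R)\le C$. As $\mathcal P_p(x,0^+)=0$, \eqref{mono} yields $0\le\mathcal P_p\le C$ on $(0,R]$ and
\[
|w_p(x,r)-w_p(x,R)|^2\le\frac Cp\log\frac Rr .
\]
This is the bound for $w_p$ in $(ii)$. We choose $h_0$ so small that, for $p$ large,
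\begin{equation}\label{h0}
r^\alpha\ge\tfrac12,\qquad w_p(x,r)\le10^{-2}\qquad\text{for }\tfrac12e^{-ph_0}\le r\le4r_0 .
\end{equation}

Let $e^{-ph_0}\le r\le2r_0$ and let $\eta$ be a cut-off function for $B_r(x)$ in $B_{2r}(x)$. By \eqref{h0} the mean of $u_p$ on $B_{2r}\setminus B_r$ is less than $\frac12$. Testing \eqref{LE} with $\eta^2(u_p-\frac12)^+$ and using Poincar\'e's inequality, we get
\[
\int_{B_r}u_p^p(u_p-\tfrac12)^+\le C\int_{B_{2r}}|\nabla u_p|^2 .
\]
Since $u^p+u^{p+1}\le7u^p(u-\frac12)^++2(3/4)^p$, it follows that
\[
\Theta_{\nu_p}(x,r)+\Theta_{m_p}(x,r)\le C\,\Theta_{\mu_p}(x,2r)+1 .
\]
By \eqref{pac}, the supremum $S$ of $\Theta_{\mu_p}(x,\cdot)$ on $[e^{-ph_0},4r_0]$ then satisfies $S\le C+CS/p$. This proves $(i)$, and \eqref{green} gives the rest of $(ii)$.

To prove $(iii)$, let $x'$ maximize $(r/2-|x'-x|)^\alpha u_p(x')$ on $\overline{B_{r/2}(x)}$. Set $\delta:=r/2-|x'-x|$ and $\gamma:=u_p(x')$. Then $\delta^\alpha\gamma\ge\frac14$ and $u_p\le2^\alpha\gamma$ in $B_{\delta/2}(x')$. Let $\rho:=\kappa\min\{\delta,\gamma^{-(p-1)/2}\}$, with $\kappa=\kappa(n)$ small. For $p$ large we have $\rho^\alpha\gamma\ge\frac18$, and in $B_\rho(x')$ we have $u_p\le2\gamma$ and $\rho^2u_p^{p-1}\le4\kappa^2$. Hence $\bar u_p(x',\rho)\ge\gamma/2$ by \eqref{green}, and
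\[
\mathcal P_p(x',r/2)\ge\mathcal P_p(x',\rho)\ge\rho^{2\alpha}\gamma^2(\pi-C\kappa^2)\ge\tfrac1{32}.
\]
By \eqref{pac} and \eqref{h0} we get $\Theta_{\mu_p}(x',r/2)\ge\frac1{64}$, which implies $(iii)$.

Finally, in $B_{r_0}(x)$ the function $pu_p$ is the sum of the Newtonian potential of $m_p\llcorner B_{r_0}(x)$ and of a harmonic function which is bounded in $L^1$. Under the assumption in $(iv)$ we apply $(i)$ on dyadic annuli and obtain
\[
p|\nabla u_p(x)|\le C+C\int_{B_{r_0}(x)}\frac{dm_p(x')}{|x-x'|^{n-1}}\le C+Cp2^{-p}r+\frac Cr .\qedhere
\]
\end{proof}

\subsection{Blow-up limits}
A \emph{blow-up of depth} $s\in[0,h_0)$ is a subsequence of the form
\[
\tilde u_p(x)=u_p(x_p+r_pO_px),\qquad \dist(x_p,K)\to0,\quad r_p\to0,\quad \frac{|\log r_p|}p\to s,
\]
where the $O_p$ are rotations. It solves $-\Delta\tilde u_p=r_p^2\tilde u_p^p$. Its measures $\tilde\mu_p,\tilde\nu_p,\tilde m_p$ are the images of $\mu_p,\nu_p,m_p$ under the rescaling, multiplied by $r_p^{-d}$. Passing to a subsequence, we always assume that they converge to measures $\mu,\nu,m$, that $p\nabla\tilde u_p\otimes\nabla\tilde u_p\,dx\wto A\mu$, and that the rescaled sets $Z_p$ converge locally to a closed set $Z$. The matrix $A$ is symmetric and nonnegative, with trace one.

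\begin{lemma}\label{blow}
For every blow-up the following holds.
\begin{itemize}
\item[$(i)$] $Z$ is the support of $\mu$, and $C^{-1}\le\Theta_\mu(x,r)\le C$ for $x\in Z$ and $r>0$.
\item[$(ii)$] $m\le C\mu$ and $\nu=\mu+\xi m$, where $\xi\in[0,Cs]$ is a constant. Moreover $\tilde u_p\to\xi$ locally uniformly outside $Z$.
\item[$(iii)$] $\dive((I-2A)\mu)=0$, the measure $\mu$ is $d$-rectifiable, and $I-2A$ is the orthogonal projection onto its tangent plane, $\mu$-a.e.
\end{itemize}
The same holds, with $\xi=0$ and for small $r$, for the limits of the original sequence in the interior of $K$.
\end{lemma}

\begin{proof}
Point $(i)$ follows from Lemma \ref{est}, and it implies $|Z|=0$. The measure $m$ is supported in $Z$ and $\Theta_m\le C$, so $m\le C\mu$.

Let $\xi_p$ be the mean of $\tilde u_p$ on $\partial B_1$. By Lemma \ref{est}$(ii)$ we may assume $\xi_p\to\xi\le Cs$. The functions $\sqrt p(\tilde u_p-\xi_p)$ are bounded in $H^1_{loc}$, and their gradients tend to zero locally uniformly outside $Z$. So they tend to zero in $L^2_{loc}$, and
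\[
\tilde\nu_p-\tilde\mu_p-\xi_p\tilde m_p=-\dive\big(p(\tilde u_p-\xi_p)\nabla\tilde u_p\big)\to0
\]
in the sense of distributions. This gives $(ii)$. For the original sequence one takes $\xi_p=0$ and uses \eqref{H}.

The equation in $(iii)$ is the limit of \eqref{stress}. The matrix $B:=I-2A$ satisfies $B\le I$ and $\operatorname{tr}B=d$. Testing with radial vector fields shows that $\Theta_\mu(x,\cdot)$ is nondecreasing. Thus the $d$-density of $\mu$ exists and is positive and finite on $Z$, and $\mu$ is rectifiable by Preiss' theorem \cite{Pr}. Let us rescale at a Lebesgue point of $B$ where $\mu$ has a tangent plane $T$. We obtain $\dive(B\,\Hd T)=0$ with $B$ constant. Test fields of the form $(x\cdot v)X(x)$ with $v\perp T$ give $Bv=0$. Since $B\le I$ and $\operatorname{tr}B=d$, the matrix $B$ is the projection onto $T$.
\end{proof}

We call a blow-up \emph{flat} if it has depth $0$ and
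\[
\mu=\nu=\theta\,\Hd P,\qquad m=c\,\Hd P
\]
for two constants $\theta>0$ and $c\ge0$. Let $\mathcal T$ be the set of all pairs $(\theta,c)$ obtained in this way. By Lemma \ref{blow}, these pairs are bounded and $\theta\ge C^{-1}$. A diagonal argument gives the following two facts.

\begin{remark}\label{tangent}
The set $\mathcal T$ is compact. If $\mu=\theta(x)\Hd Z$ and $m=c(x)\Hd Z$ are the limits of a blow-up of depth $0$, or of the original sequence in the interior of $K$, then $(\theta(x),c(x))\in\mathcal T$ for $\mu$-a.e.\ $x$. For the latter it suffices to rescale at a Lebesgue point of $c/\theta$ where $\mu$ has a tangent plane.
\end{remark}

\subsection{Good slices}\label{slices}
We fix a flat blow-up with densities $(\theta,c)$ and drop the tildes. Lemma \ref{est} remains valid for bounded $x$ and for bounded $r\ge\frac12e^{-ph_0/2}$, with an additional $o(1)$ in $(ii)$. A blow-up of this sequence at bounded centers is a blow-up of the original one, with the same depth. Locally $Z_p$ lies within $o(1)$ of $P$. On compact sets disjoint from $P$ we have $u_p=o(1)$ and $p|\nabla u_p|\le C$. Set
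\[
\mathcal E_p(z):=\int_Dp|\nabla u_p|^2dy,\qquad \tau_p(z):=\int_Dp|\nabla_zu_p|^2dy .
\]
By Lemma \ref{blow}$(iii)$, $\tau_p\to0$ in $L^1_{loc}$. Integrating the $z$-components of \eqref{stress} over $D$ gives
\[
\nabla\mathcal E_p=\dive X_p+Y_p,\qquad X_p,Y_p\to0\ \text{ in }L^1_{loc}(\R^d).
\]
Allard's strong constancy lemma (\cite{A}, see also \cite[Lemma 4.3]{DDG}) states that a sequence of nonnegative functions with this property, bounded in $L^1_{loc}$, is relatively compact in $L^1_{loc}$. Hence $\mathcal E_p\to\theta$ in $L^1_{loc}$. By the maximal inequality there is $\ep_p\to0$ such that the closed sets
\[
G_p:=\Big\{|z|\le1\ :\ \fint_{B^d_\ell(z)}\big(|\mathcal E_p-\theta|+\tau_p\big)\le\ep_p\ \text{ for all }\ell\in(0,2]\Big\}
\]
satisfy $|B_1^d\setminus G_p|\to0$. We also define
\[
g_p(z,\ell):=\frac{\nu_p(Q_\ell(z))}{\omega_d\ell^d},\qquad b_p(z,\ell):=\frac{m_p(Q_\ell(z))}{\omega_d\ell^d}.
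\]

Let $|z|\le1$ and $e^{-ph_0/2}\le\ell\le1$. Applying Lemma \ref{est}$(iii)$ to a maximal $\ell$-separated subset, we find that
\begin{equation}\label{cover}
Z_p\cap\overline{Q_\ell(z)}\ \text{ is covered by at most }\ C\fint_{B^d_{2\ell}(z)}\mathcal E_p\ \text{ balls of radius }\ell .
\end{equation}
By Lemma \ref{est}$(i)$ it follows that $g_p+b_p\le C\fint_{B^d_{2\ell}(z)}\mathcal E_p+o(1)$. In particular $g_p$ and $b_p$ are bounded on $G_p$. If $e^{-ph_0/2}\le\ell_p\to0$, then Fubini's theorem and the strong convergence of $\mathcal E_p$ give
\begin{equation}\label{means}
\fint_{B_1^d}g_p(\cdot,\ell_p)\to\theta,\qquad \fint_{B_1^d}b_p(\cdot,\ell_p)\to c,\qquad \int_{B_1^d\setminus G_p}(g_p+b_p)(\cdot,\ell_p)\to0 .
\end{equation}

\begin{proposition}\label{exh}
There exists $h_1\in(0,h_0/2)$ with the following property. Let $z_p\in G_p$, $\ell_p\to0$ and $|\log\ell_p|/p\to s\in[0,h_1]$. Along a subsequence there are $N\ge1$ and, for $j=1,\dots,N$, points $y_{j,p}\in D$, numbers $\theta_j>0$ and bounded functions $c_j$ on $\R^d$, such that:
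\begin{itemize}
\item[$(\mathcal S_1)$] $\liminf|y_{i,p}-y_{j,p}|/\ell_p>0$ for $i\ne j$;
\item[$(\mathcal S_2)$] $\dist((y_{j,p},z_p),Z_p)=o(\ell_p)$, and $Z_p\cap\overline{Q_{2\ell_p}(z_p)}$ lies within $o(\ell_p)$ of the union of the planes $\{y=y_{j,p}\}$;
\item[$(\mathcal S_3)$] $\theta-Cs\le\sum_j\theta_j\le\theta$, and
\[
b_p(z_p,\ell_p)\to\sum_j\fint_{B_1^d}c_j,\qquad \limsup g_p(z_p,\ell_p)\le\theta+Cs;
\]
\item[$(\mathcal S_4)$] if $s=0$, then $(\theta_j,c_j(z))\in\mathcal T$ for a.e.\ $z$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{STEP 1. Construction of the sheets.}
Suppose that there are points $(y_p,z_p')\in Z_p\cap\overline{Q_{2\ell_p}(z_p)}$. Consider the blow-up with center $(y_p,z_p)$ and radius $\ell_p$. Since $z_p\in G_p$, the matrix $A$ vanishes on $P$, so Lemma \ref{blow}$(iii)$ gives $\nabla_z\mu=0$. Thus $\mu=\mu'\otimes dz$, where $\mu'$ has mass at most $\theta$. By Lemma \ref{blow}$(i)$, every point in the support of $\mu'$ is an atom of mass at least $C^{-1}$.

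Therefore $\mu$ is carried by finitely many planes parallel to $P$, with constant densities $\theta_j$. On these planes $m$ has densities $c_j\le C\theta_j$, and $\nu$ has densities $\theta_j+\xi c_j$. Scaling back, the planes define the first points $y_{j,p}$.

If $(\mathcal S_2)$ fails, then along a subsequence there are points of $Z_p\cap\overline{Q_{2\ell_p}(z_p)}$ whose distance from all the previous planes, divided by $\ell_p$, diverges. We repeat the construction there. At every stage $\sum\theta_j\le\theta$, because $z_p\in G_p$. So the process stops, and $(\mathcal S_1)$ and $(\mathcal S_2)$ hold, for the moment with $N\geq0$.

Remark \ref{tangent} gives $(\mathcal S_4)$. The statements on $b_p$ and $g_p$ follow because $\xi\le Cs$ in each blow-up, and because $m_p$ and $\nu_p$ are exponentially small outside $Z_p$.

\emph{STEP 2. The energy away from the sheets is at most $Cs$.}
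We split $\mu_p(Q_{\ell_p}(z_p))/(\omega_d\ell_p^d)$, which tends to $\theta$, according to the distance from $Z_p$. The points at distance less than $\ell_p$ contribute at most $\sum\theta_j+o(1)$.

Let $r=2^k\ell_p\le\frac13$, with $k\ge0$, and consider the points whose distance lies in $[r,2r)$. By \eqref{cover} at scale $3r$, their $y$-coordinates lie in a set of area at most $Cr^2$. At these points $p|\nabla u_p|^2\le C/(pr^2)$, by Lemma \ref{est}$(iv)$. So each $k$ contributes at most $C/p$, and there are at most $C|\log\ell_p|$ values of $k$. The remaining points contribute $O(1/p)$.

Hence $\theta\le\sum\theta_j+Cs$. In particular $N\ge1$ if $h_1$ is small.
\end{proof}

\section{Refined analysis}\label{sec:ref}

\subsection{The least density}
We use the inequality of Ren and Wei \cite[Lemma 2.1]{RW}: for $f\in H_0^1(D)$,
\begin{equation}\label{RW}
\|f\|_{L^q(D)}\le D_q\sqrt q\,\|\nabla f\|_{L^2(D)},\qquad D_q\to(8\pi e)^{-1/2}\ \text{ as }q\to+\infty .
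\end{equation}

\begin{proposition}\label{lower}
If $(\theta,c)\in\mathcal T$, then $\theta\ge8\pi e$.
\end{proposition}

\begin{proof}
Take a corresponding flat blow-up and suppose that $\theta<8\pi e$. Choose $\eta>0$ with $(1+\eta)(\theta/8\pi e)^{1/2}<1-\eta$. For $z\in G_p$ and $0\le\ell\le1$ let
\[
f(y):=\fint_{B^d_{2\ell}(z)}u_p(y,z')\,dz',
\]
which means $f=u_p(\cdot,z)$ if $\ell=0$. Then $p\int_D|\nabla f|^2\le\theta+\ep_p$, and $f=o(1)$ on $\partial D$. Applying \eqref{RW} to $(f-\max_{\partial D}f)^+$, we get $\|f\|_{L^{p+1}(D)}\le(\theta/8\pi e)^{1/2}+o(1)$. Therefore
\begin{equation}\label{small}
p(1+\eta)^p\int_Df^{p+1}dy\to0,
\end{equation}
uniformly in $z$ and $\ell$. The case $\ell=0$ shows that $\nu_p(D\times G_p)\to0$.

It remains to exclude that $\nu_p$ is carried by the other slices. Let $\ell>0$ and let $\phi$ be a cut-off function for $B^d_\ell(z)$ in $B^d_{2\ell}(z)$. We test the equation with $p(u_p-f)\phi^2$ in $Q_{2\ell}(z)$. Poincar\'e's inequality in the $z$ variable and the bounds on $\{|y|=1\}$ give
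\[
\int_{Q_{2\ell}(z)}(u_p-f)\phi^2\,dm_p\le C\mu_p(Q_{2\ell}(z))+C\ell^d\le C\ell^d .
\]
Since $u^pf\le(1+\eta)^{-1}u^{p+1}+(1+\eta)^pf^{p+1}$, we deduce from \eqref{small} that
\[
\nu_p(Q_\ell(z))\le C\ell^d\qquad\text{for all }z\in G_p,\ 0<\ell\le1 .
\]
By Vitali's lemma there are disjoint balls $B^d_{\delta_i}(z_i)\subset B_1^d\setminus G_p$, with $\delta_i=\dist(z_i,G_p)$, whose fivefold enlargements cover $B^d_{1/2}\setminus G_p$. Each enlargement is contained in a ball of radius $6\delta_i$ centered in $G_p$. Hence
\[
\nu_p\big(D\times(B^d_{1/2}\setminus G_p)\big)\le C\sum_i\delta_i^d\le C|B_1^d\setminus G_p|\to0 .
\]
Thus $\nu_p(Q_{1/2}(0))\to0$, which contradicts $\nu=\theta\,\Hd P$.
\end{proof}

\subsection{The inequality between flux and energy}
Let
\[
F(\theta):=\Big(8\pi\theta\Big\lfloor\frac\theta{8\pi e}\Big\rfloor\Big)^{1/2}.
\]
By the Cauchy--Schwarz inequality, $\sum F(\theta_j)\le F(\sum\theta_j)$.

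\begin{proposition}\label{flux}
If $(\theta,c)\in\mathcal T$, then $c\le F(\theta)$.
\end{proposition}

\begin{proof}
Suppose not, and let $\theta_0$ be the infimum of the first coordinates of the pairs which violate the inequality. Choose such a pair with $\theta<\theta_0+8\pi e$. Since $\mathcal T$ is compact, we may take $c$ to be the largest number with $(\theta,c)\in\mathcal T$. Fix a corresponding flat blow-up and set $\delta_0:=(c-F(\theta))/2>0$. Let $\ep>0$ be small, with $2\sqrt\ep\le\delta_0$. Below, the constants $C$ do not depend on $\ep$.

\smallskip
\emph{STEP 1. There is $h\in(0,h_1)$ such that, for $p$ large, $z\in G_p$ and $e^{-ph}\le\ell\le h$:}
\begin{itemize}
\item[(a)] $b_p(z,\ell)\le c+\ep$;
\item[(b)] \emph{if $b_p(z,\ell)\ge c-\delta_0$, then the $y$-coordinates of any two points of $Z_p\cap\overline{Q_\ell(z)}$ differ by at most $\ell/2$.}
\end{itemize}
Otherwise (a) or (b) fails along a sequence $(z_p,\ell_p)$ to which Proposition \ref{exh} applies with $s=0$. Then $\sum\theta_j=\theta$, and each $\theta_j\ge8\pi e$ by $(\mathcal S_4)$ and Proposition \ref{lower}.

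If $N\ge2$, then $\theta_j<\theta_0$ for all $j$. So $c_j\le F(\theta_j)$ a.e., and $\lim b_p(z_p,\ell_p)\le F(\theta)=c-2\delta_0$. If $N=1$, then $c_1\le c$ a.e.\ by the maximality of $c$, and the conclusion of (b) holds by $(\mathcal S_2)$. In both cases neither (a) nor (b) fails, a contradiction.

\smallskip
\emph{STEP 2. Choice of a slice.}
Let $\ell_*:=e^{-ph}$, and let $f_p:=(c-b_p(\cdot,\ell_*))^+$ on $B_1^d$, extended by zero. By (a) and \eqref{means} we have $\fint_{B_1^d}f_p\le\ep+o(1)$. Let $G_p'$ be the set of those $z\in G_p$ with $|z|\le1-1/p$ at which the maximal function of $f_p$ is at most $\sqrt\ep$. Then $|B_1^d\setminus G_p'|\le C\sqrt\ep$ for $p$ large. For $z\in G_p'$, Fubini's theorem gives
\begin{equation}\label{blower}
b_p(z,\ell)\ge\Big(1-\frac1p\Big)^d\fint_{B^d_{\ell-\ell_*}(z)}b_p(\cdot,\ell_*)\ge c-2\sqrt\ep\qquad\text{if }p\ell_*\le\ell\le\frac1p .
\end{equation}

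Fix $t\in(0,h)$. By $(\mathcal S_3)$ we have $g_p(\cdot,e^{-pt})\le\theta+Ct+o(1)$ uniformly on $G_p$. Together with \eqref{means}, this yields
\[
\int_{G_p'}\big(\theta-g_p(\cdot,e^{-pt})\big)=\int_{G_p\setminus G_p'}\big(g_p(\cdot,e^{-pt})-\theta\big)+o(1)\le C\sqrt\ep\,t+o(1).
\]
Now fix $s\in(0,h/2)$. We multiply by $e^{-4t}t^{-4}$ and integrate in $t$, recalling that $g_p$ is bounded on $G_p$. It follows that there are $z_p\in G_p'$ with
\begin{equation}\label{choice}
\int_s^{h/2}e^{-4t}\big(\theta-g_p(z_p,e^{-pt})\big)\frac{dt}{t^4}\le\frac{C\sqrt\ep}{s^2}+o(1).
\end{equation}

\smallskip
\emph{STEP 3. Choice of a center.}
By Proposition \ref{exh}, along a subsequence there are points $x_p\in Z_p\cap\overline{Q_{\ell_*}(z_p)}$. We claim that for every fixed $t\in(0,h)$, with $\ell=e^{-pt}$,
\begin{equation}\label{capture}
\Theta_{\nu_p}(x_p,\ell)=g_p(z_p,\ell)+o(1),\qquad \Theta_{m_p}(x_p,\ell)=b_p(z_p,\ell)+o(1).
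\end{equation}
Apply Proposition \ref{exh} to $(z_p,\ell)$ along any subsequence. If $N\ge2$, then $|y_{1,p}-y_{2,p}|\ge\kappa\ell$ for some $\kappa\in(0,1]$. By $(\mathcal S_2)$, the set $Z_p\cap Q_{\kappa\ell}(z_p)$ then contains two points whose $y$-coordinates differ by more than $\kappa\ell/2$. This contradicts (b) and \eqref{blower} at scale $\kappa\ell$.

Thus $N=1$, and $|x_p-(y_{1,p},z_p)|=o(\ell)$ because $\ell_*=o(\ell)$. In the blow-up with center $x_p$ and radius $\ell$, the limits $\nu$ and $m$ are absolutely continuous with respect to $\Hd P$. So they give the same mass to $B_1$ and to $\R^2\times B_1^d$. Since $\nu_p$ and $m_p$ are negligible outside $Z_p$, \eqref{capture} follows.

\smallskip
\emph{STEP 4. The Pohozaev inequality.}
Let $w(t):=w_p(x_p,e^{-pt})$ and $\mathcal P(t):=\mathcal P_p(x_p,e^{-pt})$. By Lemma \ref{est}$(ii)$, $w$ is bounded on $[0,h]$ and $w(0)=o(1)$. Since $\dist(x_p,P)\to0$, we have $\mathcal P(0)\le\theta+o(1)$. In the variable $t$, formulas \eqref{pac} and \eqref{mono} read
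\[
\mathcal P(t)=\big(e^{-4t}+o(1)\big)\Theta_{\nu_p}(x_p,e^{-pt})-\pi(w^2)',\qquad \mathcal P(t)+4\pi\int_0^t(w')^2\le\mathcal P(0).
\]
Moreover $\int_0^t(w')^2\ge(w(t)-w(0))^2/t$. Hence, uniformly for $t\in[s,h/2]$,
\[
-\pi t^4\Big(\frac{w^2}{t^4}\Big)'=\frac{4\pi w^2}t-\pi(w^2)'\le4\theta t+e^{-4t}\big(\theta-\Theta_{\nu_p}(x_p,e^{-pt})\big)+o(1),
\]
where we used $1-e^{-4t}\le4t$. We divide by $t^4$ and integrate over $[s,h/2]$. By \eqref{capture}, dominated convergence and \eqref{choice},
\begin{equation}\label{upperw}
\pi w(s)^2\le\big(2\theta+C\sqrt\ep\big)s^2+\frac{Cs^4}{h^4}+o(1).
\end{equation}

\smallskip
\emph{STEP 5. Green's formula.}
By \eqref{green}, \eqref{capture} and \eqref{blower},
\[
w(s)\ge e^{-p\alpha s}\,\bar u_p(x_p,e^{-ps})\ge\frac{e^{-p\alpha s}}{2\pi}\int_0^s\Theta_{m_p}(x_p,e^{-pt})\,dt\ge\frac{e^{-2s}}{2\pi}(c-2\sqrt\ep)\,s-o(1).
\]
We insert this in \eqref{upperw} and let $p\to+\infty$. Then we divide by $s^2$ and let $s\to0$, and finally $\ep\to0$. The result is $c^2\le8\pi\theta$. Since $\theta\ge8\pi e$, this gives $c\le F(\theta)$, a contradiction.
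\end{proof}

\subsection{The proof of Theorem \ref{main}}
We exhaust $\Omega$ by compact sets and take a diagonal subsequence. Let $\Sigma$ be the support of the limit of $\mu_p$. Point $(i)$ is Lemma \ref{blow} for the original sequence. By Remark \ref{tangent}, at $\mathcal H^d$-a.e.\ $x\in\Sigma$ the pair $(\theta(x),c(x))$ belongs to the set $\mathcal T$ of one of these compact sets. Points $(ii)$ and $(iii)$ then follow from Propositions \ref{lower} and \ref{flux}. \qed

\section{Solutions with non-quantized energy}\label{sec:ex}

We first construct periodic solutions of the Liouville equation in $\R^3$ by bifurcation from the planar bubble. We use the argument of Crandall and Rabinowitz \cite{CR}, as Dancer \cite{Da} did for other equations. The underlying instability is known in astrophysics as the fragmentation of an isothermal cylinder \cite{N}.

Let $\mathcal C:=\R^2\times(\R/2\pi\mathbb Z)$, with coordinates $(y,\zeta)$ and $\rho=|y|$. All functions on $\mathcal C$ are continuous, radial in $y$ and even in $\zeta$. We write $f=\bar f(\rho)+f^\perp$, where $\bar f$ is the mean in $\zeta$. Let $X$ and $Y$ be the Banach spaces defined by the norms
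\[
\|v\|_X:=\sup\frac{|v|}{\log(e+\rho)},\qquad \|f\|_Y:=\sup(1+\rho)^3|f| .
\]
In Appendix \ref{app} we define, for $2<R\le\infty$, bounded operators $\mathcal G_R:Y\to X$ such that $v=\mathcal G_Rf$ satisfies
\begin{equation}\label{GR}
\begin{gathered}
-\Delta v=f\ \text{ for }\rho<R,\qquad v^\perp=0\ \text{ for }\rho\ge R,\\
\bar v(\rho)=-\int_0^\rho\bar f(r)\,r\log\frac\rho r\,dr .
\end{gathered}
\end{equation}

\subsection{The limit problem}
The planar bubbles are
\[
U_\lambda(\rho):=\lambda-2\log\Big(1+\frac{e^\lambda\rho^2}8\Big),\qquad \int_{\R^2}e^{U_\lambda}dy=8\pi .
\]
The operator $-\Delta-e^{U_0}$ on $L^2(\R^2)$ has a negative eigenvalue $-\kappa^2$, as does every planar Schr\"odinger operator with such an attractive potential. Stereographic projection turns its quadratic form into $\int_{\mathbb S^2}(|\nabla\phi|^2-2\phi^2)$, which has index one. So $-\kappa^2$ is simple and is the only negative eigenvalue. Its eigenfunction $\psi$ is radial and decays exponentially. Define $\lambda_0$ by $\kappa^2e^{\lambda_0}=1$, and set
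\[
\Psi_\lambda:=\psi(e^{\lambda/2}\rho)\cos\zeta,\qquad \Psi:=\Psi_{\lambda_0},\qquad \Lambda(\phi):=\int_{\mathcal C}e^{U_{\lambda_0}}\Psi\phi,\qquad X_1:=\ker\Lambda\subset X .
\]
By Lemma \ref{nem}, the map $\mathcal F(\lambda,v):=v-\lambda-\mathcal G_\infty(e^v)$ is smooth near $(\lambda_0,U_{\lambda_0})$. Moreover $\mathcal F(\lambda,U_\lambda)=0$. Hence
\[
\Phi(t,\lambda,\chi):=t^{-1}\mathcal F\big(\lambda,U_\lambda+t(\Psi+\chi)\big),\qquad\chi\in X_1,
\]
extends smoothly to $t=0$.

\begin{proposition}\label{bif}
There exist $t_0>0$ and a smooth curve $(\lambda(t),\chi(t))$, $0\le t\le t_0$, starting at $(\lambda_0,0)$, along which $\Phi=0$ and $D_{(\lambda,\chi)}\Phi$ is invertible. The functions $v_t:=U_{\lambda(t)}+t(\Psi+\chi(t))$ solve $-\Delta v=e^v$ in $\mathcal C$, and their mass per unit length
\[
\sigma(t):=\frac1{2\pi}\int_{\mathcal C}e^{v_t}
\]
is continuous, with $\sigma(0)=8\pi$ and $\sigma(t)<8\pi$ for $t>0$.
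\end{proposition}

\begin{proof}
We have $\Phi(0,\lambda,\chi)=\mathcal L_\lambda(\Psi+\chi)$, where $\mathcal L_\lambda\phi:=\phi-\mathcal G_\infty(e^{U_\lambda}\phi)$. By Lemma \ref{lin}, $\mathcal L_\lambda$ is a compact perturbation of the identity.

Let $\mathcal L_{\lambda_0}\phi=0$. Then $\bar\phi$ solves a homogeneous Volterra equation, so $\bar\phi=0$. For $j\ge1$, the coefficient $\phi_j$ of $\cos j\zeta$ belongs to $L^2(\R^2)$ and solves $(-\Delta-e^{U_{\lambda_0}})\phi_j=-j^2\phi_j$. The only negative eigenvalue of this operator is $-1$. So the kernel of $\mathcal L_{\lambda_0}$ is spanned by $\Psi$.

Since $\mathcal G_\infty$ is symmetric on functions with zero mean in $\zeta$, and $\mathcal G_\infty(e^{U_{\lambda_0}}\Psi)=\Psi$, the range of $\mathcal L_{\lambda_0}$ is contained in $X_1$. It is therefore equal to $X_1$.

By scaling, $\mathcal L_\lambda\Psi_\lambda=(1-\kappa^2e^\lambda)\,\mathcal G_\infty\Psi_\lambda$. Differentiating at $\lambda_0$ and applying $\Lambda$, we get
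\[
\Lambda\big((\partial_\lambda\mathcal L_\lambda)|_{\lambda_0}\Psi\big)=-\Lambda(\mathcal G_\infty\Psi)=-\int_{\mathcal C}\Psi^2\ne0 .
\]
As $\Lambda(\Psi)>0$, it follows that $D_{(\lambda,\chi)}\Phi(0,\lambda_0,0):\R\times X_1\to X$ is an isomorphism. The implicit function theorem gives the curve.

We now multiply the equation of $v_t$ by $y\cdot\nabla_yv_t$ and integrate over $\{\rho<R\}$. By \eqref{GR} and Lemma \ref{lin}, as $\rho\to\infty$ we have $\rho\,\partial_\rho v_t\to-\sigma(t)/2\pi$, $\rho\,\partial_\zeta v_t\to0$ and $\rho^2e^{v_t}\to0$. Letting $R\to\infty$ we obtain the Pohozaev identity
\[
\frac{\sigma(t)^2}{4\pi}+\frac1{2\pi}\int_{\mathcal C}(\partial_\zeta v_t)^2=2\sigma(t).
\]
For $t>0$ we have $\Lambda(v_t)=t\Lambda(\Psi)\ne0$. So $v_t$ depends on $\zeta$, and $\sigma(t)<8\pi$.
\end{proof}

\begin{remark}
The functions $v_t(jx)+2\log j$ solve the Liouville equation in $\R^3$, and as $j\to\infty$ their masses concentrate on a line with density $\sigma(t)<8\pi$. So the planar quantization of Li and Shafrir \cite{LS} does not extend to higher dimensions either.
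\end{remark}

\subsection{The proof of Theorem \ref{counter}}
Set $M_*:=e^{4\pi/\sigma(t_0)}>\sqrt e$. Given $M\in(\sqrt e,M_*)$, let
\[
\sigma_M:=\frac{4\pi}{\log M}\in(\sigma(t_0),8\pi),
\]
and choose $t_1\in(0,t_0)$ with $\sigma(t_1)>\sigma_M$. The radii $R_p:=2\pi/L_p$ satisfy $\frac1p\log R_p\to2\pi/\sigma_M$.

\smallskip
\emph{STEP 1. The curve persists for large $p$.}
Let $\mathcal N_p(v):=(1+v/p)_+^p$. Define $\Phi_p$ as $\Phi$, with $\mathcal G_{R_p}\mathcal N_p(v)$ in place of $\mathcal G_\infty(e^v)$. By Lemmas \ref{lin} and \ref{nem}, $\Phi_p\to\Phi$ together with the first derivatives in $(\lambda,\chi)$, uniformly for $t\in[t_1,t_0]$ and $(\lambda,\chi)$ near $(\lambda(t),\chi(t))$.

Let $J_t$ be the derivative $D_{(\lambda,\chi)}\Phi$ along the curve. For $p$ large, the map $(\lambda,\chi)\mapsto(\lambda,\chi)-J_t^{-1}\Phi_p(t,\lambda,\chi)$ is a contraction of a ball of fixed small radius around $(\lambda(t),\chi(t))$. Its fixed points give solutions of
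\[
v_{p,t}=\lambda_p(t)+\mathcal G_{R_p}\mathcal N_p(v_{p,t}),\qquad \Lambda(v_{p,t})=t\Lambda(\Psi).
\]
They depend continuously on $t\in[t_1,t_0]$, and $v_{p,t}\to v_t$ in $X$ uniformly in $t$.

\smallskip
\emph{STEP 2. The boundary condition.}
We have $\mathcal N_p(v_{p,t})\to e^{v_t}$ in $Y$. So the formula for the mean in \eqref{GR} gives, uniformly in $t$,
\[
\frac{\bar v_{p,t}(R_p)}p=-\frac{\sigma(t)+o(1)}{2\pi}\,\frac{\log R_p}p\ \longrightarrow\ -\frac{\sigma(t)}{\sigma_M}.
\]
The limit is smaller than $-1$ at $t_1$ and larger than $-1$ at $t_0$. Hence for $p$ large there is $t_p\in(t_1,t_0)$ with $\bar v_{p,t_p}(R_p)=-p$, and $\sigma(t_p)\to\sigma_M$. The function $v_p:=v_{p,t_p}$ solves
\[
-\Delta v_p=\mathcal N_p(v_p)\ \text{ for }\rho<R_p,\qquad v_p=-p\ \text{ for }\rho=R_p .
\]
It is a classical solution by elliptic regularity, and $v_p>-p$ for $\rho<R_p$ by the strong maximum principle. Since $\Lambda(v_p)\ne0$, its minimal period in $\zeta$ is $2\pi$.

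\smallskip
\emph{STEP 3. Scaling back.}
Set
\[
u_p(y,z):=a_p\Big(1+\frac{v_p(R_py,R_pz_1)}p\Big),\qquad a_p:=\Big(\frac{R_p^2}p\Big)^{\frac1{p-1}}\to M .
\]
Then $u_p$ solves \eqref{LE} in $D\times\R^d$, vanishes on the boundary, and has minimal period $L_p$. Since $v_p\le C$ and $v_p(0)\ge-C$, we have $\|u_p\|_\infty\to M$. Moreover
\[
pu_p^p=a_pR_p^2\Big(1+\frac{v_p}p\Big)^p,\qquad pu_p^{p+1}=a_p^2R_p^2\Big(1+\frac{v_p}p\Big)^{p+1},
\]
and both powers of $1+v_p/p$ are bounded by $C(1+\rho)^{-3}$. By dominated convergence, and because $L_p\to0$,
\[
m_p\wto M\sigma_M\,\Hd P,\qquad \nu_p\wto M^2\sigma_M\,\Hd P .
\]
Finally, the mean of $pu_p$ over a period vanishes on $\partial D$, and its Laplacian is bounded in $L^1(D)$. So this mean is bounded in $L^1(D)$, and \eqref{H} holds. \qed

\appendix
\section{Some properties of the operators $\mathcal G_R$ and $\mathcal N_p$}\label{app}

Let $\Gamma$ be the Green function of $-\Delta$ on $\mathcal C$, acting on functions with zero mean in $\zeta$. Its Fourier coefficients are the Green functions of $-\Delta+j^2$ in $\R^2$, $j\ge1$. Both $\Gamma$ and $\nabla\Gamma$ are locally integrable and decay exponentially in $\rho$.

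For $f\in Y$ we define $v=\mathcal G_\infty f$ by $v^\perp:=\Gamma*f^\perp$, with $\bar v$ as in \eqref{GR}. For $R<\infty$, let $H_R$ be the harmonic function in $\{\rho<R\}$ which equals $v^\perp$ on $\{\rho=R\}$. It has zero mean in $\zeta$. We set $\mathcal G_Rf:=v-H_R$ for $\rho\le R$ and $\mathcal G_Rf:=\bar v$ for $\rho\ge R$. Then \eqref{GR} holds.

\begin{lemma}\label{lin}
The operator $\mathcal G_\infty:Y\to X$ is bounded, and $v=\mathcal G_\infty f$ satisfies
\[
|v^\perp|+|\nabla v^\perp|\le C\|f\|_Y(1+\rho)^{-3}.
\]
Moreover $\|\mathcal G_R-\mathcal G_\infty\|\le CR^{-3}$, and $\phi\mapsto\mathcal G_\infty(e^{U_\lambda}\phi)$ is compact on $X$.
\end{lemma}

\begin{proof}
The first two statements follow from the formula for $\bar v$ and from the decay of $\Gamma$. The maximum principle gives $|H_R|\le CR^{-3}\|f\|_Y$, and hence the third one.

If $\phi_j$ is bounded in $X$, then $|e^{U_\lambda}\phi_j|\le C(1+\rho)^{-4}\log(e+\rho)$. The functions $\mathcal G_\infty(e^{U_\lambda}\phi_j)$ are locally bounded in $C^1$. As $\rho\to\infty$ they equal $A_j\log\rho+O(1)$, uniformly in $j$, with $A_j$ bounded. So a subsequence converges in $X$.
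\end{proof}

\begin{lemma}\label{nem}
On the ball $\|v-U_{\lambda_0}\|_X<\frac14$, the map $v\mapsto e^v$ is smooth with values in $Y$. The maps $\mathcal N_p$ are of class $C^1$ and converge to it uniformly, together with their first derivatives.
\end{lemma}

\begin{proof}
On this ball $v\le C-\frac{15}4\log(e+\rho)$. For $p$ large, the values at $v$ of the exponential, of $\mathcal N_p$, and of their first two derivatives are at most $Ce^{9v/10}\le C(1+\rho)^{-27/8}$. After multiplication by any power of $\log(e+\rho)$, this bound is $o(\rho^{-3})$ as $\rho\to\infty$. It remains to use Taylor's formula and the fact that $\mathcal N_p\to\exp$ in $C^1_{loc}(\R)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AG} Adimurthi, M. Grossi, \emph{Asymptotic estimates for a two-dimensional problem with polynomial nonlinearity}, Proc. Amer. Math. Soc. 132 (2004).
\bibitem{A} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986).
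\bibitem{BBO} F. Bethuel, H. Brezis, G. Orlandi, \emph{Asymptotics for the Ginzburg--Landau equation in arbitrary dimensions}, J. Funct. Anal. 186 (2001).
\bibitem{CR} M. G. Crandall, P. H. Rabinowitz, \emph{Bifurcation from simple eigenvalues}, J. Funct. Anal. 8 (1971).
\bibitem{Da} E. N. Dancer, \emph{New solutions of equations on $\R^n$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 30 (2001).
\bibitem{DFI} F. De Marchis, H. Fourti, I. Ianni, \emph{Sharp boundary concentration for a two-dimensional nonlinear Neumann problem}, arXiv preprint (2024).
\bibitem{DGIP} F. De Marchis, M. Grossi, I. Ianni, F. Pacella, \emph{Asymptotic analysis and energy quantization for the Lane--Emden problem in dimension two}, arXiv:1802.03432.
\bibitem{DIP1} F. De Marchis, I. Ianni, F. Pacella, \emph{Asymptotic analysis and sign-changing bubble towers for Lane--Emden problems}, J. Eur. Math. Soc. 17 (2015).
\bibitem{DIP2} F. De Marchis, I. Ianni, F. Pacella, \emph{Asymptotic profile of positive solutions of Lane--Emden problems in dimension two}, J. Fixed Point Theory Appl. 19 (2017).
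\bibitem{DDG} G. De Philippis, A. De Rosa, F. Ghiraldin, \emph{Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies}, Comm. Pure Appl. Math. 71 (2018).
\bibitem{GP} Q. Guo, Y. Pu, \emph{Concentration of positive solutions to the planar Lane--Emden system with two large exponents}, arXiv:2612.03324.
\bibitem{HT} J. E. Hutchinson, Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations 10 (2000).
\bibitem{LS} Y. Y. Li, I. Shafrir, \emph{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two}, Indiana Univ. Math. J. 43 (1994).
\bibitem{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999).
\bibitem{LR} F.-H. Lin, T. Rivi\`ere, \emph{Complex Ginzburg--Landau equations in high dimensions and codimension two area minimizing currents}, J. Eur. Math. Soc. 1 (1999).
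\bibitem{N} M. Nagasawa, \emph{Gravitational instability of the isothermal gas cylinder with an axial magnetic field}, Progr. Theoret. Phys. 77 (1987).
\bibitem{P} F. Pacard, \emph{Partial regularity for weak solutions of a nonlinear elliptic equation}, Manuscripta Math. 79 (1993).
\bibitem{PS} A. Pigati, D. Stern, \emph{Quantization and non-quantization of energy for higher-dimensional Ginzburg--Landau vortices}, Ars Inven. Anal. (2023).
\bibitem{Pr} D. Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987).
\bibitem{RW} X. Ren, J. Wei, \emph{On a two-dimensional elliptic problem with large exponent in nonlinearity}, Trans. Amer. Math. Soc. 343 (1994).
\bibitem{T} P.-D. Thizy, \emph{Sharp quantization for Lane--Emden problems in dimension two}, Pacific J. Math. 300 (2019).
\bibitem{WW} K. Wang, J. Wei, \emph{Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems}, Int. Math. Res. Not. (2015).
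\bibitem{BT} \emph{On bubble tree convergence in the two-dimensional Lane--Emden problem}, arXiv:2612.16443.
\end{thebibliography}

\end{document}
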